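# Ostrowski digits of prime numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gelfond's problem on the sum of digits of primes has been solved in integer bases and in the Fibonacci numeration. We treat it in the Ostrowski numeration attached to an arbitrary irrational number, with no Diophantine hypothesis. The basic estimate is an asymptotic formula for the mean value over primes of an additive character of the digits, uniform in the numeration and in the character. For almost every irrational we also obtain a local law in total variation.

**Keywords:** Ostrowski numeration, sum of digits, prime numbers, bilinear forms, local laws.

**2020 Mathematics Subject Classification:** 11A63, 11K50, 11L20, 11N60.

## 1. Introduction and statement of results

Gelfond [5] asked whether the sum of the base $b$ digits of the primes is equidistributed modulo $m$ when $(m,b-1)=1$. Mauduit & Rivat [10] showed that it is. Here we study the same question for the numerations provided by continued fractions.

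Let $\alpha=[0;a_1,a_2,\dots]$ be irrational, and put $q_0=1$, $q_1=a_1$, $q_{k+1}=a_{k+1}q_k+q_{k-1}$. Every integer $n\ge0$ has a unique Ostrowski expansion
$$n=\sum_{k\ge0}\varepsilon_k(n)q_k,$$
where $0\le\varepsilon_0<a_1$ and, for $k\ge 1$, $0\le\varepsilon_k\le a_{k+1}$, with $\varepsilon_{k-1}=0$ whenever $\varepsilon_k=a_{k+1}$. We consider the sum of digits $s(n):=\sum_k\varepsilon_k(n)$ and, more generally, the functions
$$f(n):=\sum_{k\ge0}\vartheta_k\varepsilon_k(n)\qquad(\vartheta_k\in\mathbb R).\tag{1.1}$$

The distribution of $s$ over the integers was studied by Coquet, Rhin & Toffin [2]. Over the primes, Drmota, Müllner & Spiegelhofer [3] settled the Fibonacci case, in which all $a_k$ equal 1. As far as we know, the problem has remained open for general $\alpha$, where the digits may be unbounded and the numeration has no self-similarity.

Write $\mathrm e(t):=e^{2\pi it}$, let $c_r(n)$ be Ramanujan's sum, and let $p$ always denote a prime.

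**Theorem 1.1.** *Uniformly for all irrational $\alpha\in(0,1)$, all $f$ of the form (1.1), $x\ge16$ and $1\le Q\le(\log x)^2$, we have*
$$\frac1{\pi(x)}\sum_{p\le x}\mathrm e(f(p))=\sum_{r\le Q}\frac{\mu(r)}{\varphi(r)}\,\frac1x\sum_{n\le x}c_r(n)\mathrm e(f(n))+O\Big(\frac1{Q^{1/4}}+\frac{\log\log x}{\sqrt{\log x}}\Big).$$

Equidistribution modulo $m$ requires an arithmetical hypothesis: if all $q_k\equiv1\pmod m$, then $s(n)\equiv n\pmod m$. The following condition plays the part of $(m,b-1)=1$:
$$\sum_{q_k\not\equiv c\ (\mathrm{mod}\ \varpi)}\Big(1-\frac{q_k}{q_{k+1}}\Big)=\infty\quad\text{for every prime }\varpi\mid m\text{ and every }c\in\mathbb Z.\tag{1.2}$$

**Theorem 1.2.** *Let $\alpha\in(0,1)$ be irrational. For every irrational $\vartheta$, the numbers $\vartheta s(p)$ are uniformly distributed modulo $1$. If $m\ge2$ satisfies (1.2), then, for every integer $a$,*
$$\#\{p\le x:\ s(p)\equiv a\ (\mathrm{mod}\ m)\}\sim\pi(x)/m\qquad(x\to\infty).$$

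*Examples.* If $\varpi\nmid a_{k+1}$, then $q_{k-1},q_k,q_{k+1}$ are not all congruent modulo $\varpi$. Moreover, $1-q_k/q_{k+1}$ is at least $1/(a_k+2)$, and at least $1/2$ when $a_{k+1}\ge2$. Hence (1.2) holds in the following cases.

(i) The $a_k$ are bounded, and no prime factor of $m$ divides all but finitely many of them.

(ii) For each prime $\varpi\mid m$, there are infinitely many $k$ with $\varpi\nmid a_{k+1}$ and $a_k,a_{k+1},a_{k+2}\ge2$. This covers every $m$ for almost all $\alpha$, and also for many Liouville numbers.

(iii) $\alpha=e-2=[0;1,2,1,1,4,1,1,6,\dots]$ and $m$ is arbitrary.

Our last result concerns individual values of $s(p)$.

**Theorem 1.3.** *For almost every $\alpha$, we have*
$$\sum_{k\ge0}\Big|\frac{\#\{p\le x:s(p)=k\}}{\pi(x)}-\frac{\#\{n\le x:s(n)=k\}}x\Big|\ll_\alpha\frac1{(\log x)^{1/13}}\qquad(x\ge2).\tag{1.3}$$
*Furthermore, all but $O_\alpha(X^{13/14})$ positive integers $k\le X$ are of the form $s(p)$.*

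*Remarks.* (i) The implied constant in Theorem 1.1 is absolute, but ineffective.

(ii) In the Fibonacci case, [3] gives more: a power saving in Theorem 1.2, and a prime with $s(p)=k$ for every large $k$. We do not obtain these refinements.

## 2. The key argument

Put $\mathbb T:=\mathbb R/\mathbb Z$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. We use three standard facts, valid for $k\ge1$; see [1], [12].

* **(O1)** The digits $\varepsilon_0(n),\dots,\varepsilon_{k-1}(n)$ all vanish if and only if $n\alpha$ belongs to a certain arc $A_k\subset\mathbb T$. These arcs decrease with $k$. If $q_k>1$, the length of $A_k$ is at most $2\|q_{k-1}\alpha\|<2/q_k$. We set $A_0:=\mathbb T$.
* **(O2)** The integers described in (O1) cut $\mathbb N$ into blocks of length $q_k$ or $q_{k-1}$. On the block starting at $n_0$, we have $f(n_0+j)=f(n_0)+f(j)$.
* **(O3)** Any $q_k$ consecutive points $n\alpha$ are at mutual distance at least $\|q_{k-1}\alpha\|$.

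If the lowest non-zero digit of $n$ has index $k$, then
$$f(n)-f(n-1)=\vartheta_k-f(q_k-1).\tag{2.1}$$
So $f(n+h)-f(n)$ is a function of $n\alpha$ modulo 1. After one differencing, a bilinear sum of $\mathrm e(f(mn))$ therefore involves functions on $\mathbb T$ dilated by different integers $m$. The next lemma says that such dilates are almost orthogonal.

**Lemma 2.1.** *Let $1\le Y\le J$, let $I$ be an interval of $N$ integers, and let $\mathcal M$ be a finite set of integers. For $m\in\mathcal M$, let $\Psi_m:\mathbb T\to\mathbb C$ have modulus at most $B$ and total variation at most $BY$. Suppose that no arc of length $1/N$ contains $jm\alpha$ for more than $\Delta$ pairs $(m,j)$ with $m\in\mathcal M$, $0<|j|\le J$. Then*
$$\sum_{n\in I}\Big|\sum_{m\in\mathcal M}\Big\{\Psi_m(mn\alpha)-\int_{\mathbb T}\Psi_m\Big\}\Big|\ll NB\Big\{\sqrt{\Delta|\mathcal M|}+|\mathcal M|\sqrt{Y/J}\Big\}.$$

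*Proof.* We may assume the $\Psi_m$ real. Put $\eta:=(JY)^{-1/2}$, and let $\Psi_m^+(t)$, $\Psi_m^-(t)$ be the supremum and infimum of $\Psi_m$ on $(t-\eta,t+\eta)$. Their integrals differ from $\int\Psi_m$ by $O(\eta BY)$.

Convolve $\Psi_m^\pm$ with the Fejér kernel of order $\lfloor J\rfloor$, whose mass outside $(-\eta,\eta)$ is $O(1/\eta J)$, and remove the constant terms. We obtain trigonometric polynomials $T_m^\pm$ with frequencies $0<|j|\le J$ and $\|T_m^\pm\|_2\le B$, such that everywhere
$$T_m^--O\big(B\sqrt{Y/J}\big)\le\Psi_m-\textstyle\int\Psi_m\le T_m^++O\big(B\sqrt{Y/J}\big).$$
The dual large sieve inequality gives
$$\sum_{n\in I}\Big|\sum_{m\in\mathcal M}T^\pm_m(mn\alpha)\Big|^2\ll N\Delta|\mathcal M|B^2,$$
and we conclude by Cauchy's inequality. ∎

The lemma yields cancellation once the part of $\mathrm e(f)$ that correlates with linear phases has been removed. For that part we use a theorem of Matomäki, Radziwiłł, Shao, Tao & Teräväinen. Given $x$, put
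$$z:=\exp\{(\log x)^{1/10}\},\qquad P:=\prod_{p<z}p,\qquad\Lambda^\sharp(n):=\frac P{\varphi(P)}\mathbf 1_{(n,P)=1}.$$
The following is [9; th. 1.1(ii)] for linear phases, in integrated form.

**Theorem 2.2 ([9]).** *Let $A,\epsilon>0$ and $x^{1/3+\epsilon}\le Z\le x^{1-\epsilon}$. Then*
$$\int_x^{2x}\sup_{\beta\in\mathbb R}\Big|\sum_{t<n\le t+Z}\{\Lambda(n)-\Lambda^\sharp(n)\}\mathrm e(\beta n)\Big|\,dt\ll_{A,\epsilon}\frac{xZ}{(\log x)^A}.$$

Several devices used below come from earlier work. Differencing to remove high digits is due to Mauduit & Rivat [10], and independence of dilates of a rotation is exploited in [3]. Approximation of a cocycle by a periodic sequence times a phase is used by Kanigowski, Lemańczyk & Radziwiłł [7] for analytic skew products. We discard products of two nearly equal primes as in Duke, Friedlander & Iwaniec [4], and use a sieve majorant in the manner of Ramaré & Ruzsa [11]. For the large sieve, upper bound sieves and Kloosterman sums, see [6].

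## 3. Proof of Theorem 1.1

Let $x$ be large and $\ell:=\log x$. We work on the range $x<n\le2x$, written $n\sim x$. All implied constants in this section are absolute. Put
$$S(\beta):=\frac1x\sum_{n\sim x}\mathrm e(f(n)-\beta n).$$
A starred sum runs over the reduced classes $a$ modulo $r$.

**Lemma 3.1.** *For $Q\ge1$, we have* $\displaystyle\sum_{Q<r\le x^{1/10}}\frac1{\varphi(r)}\sum_a{}^{*}\,|S(a/r)|\ll Q^{-1/4}$.

*Proof.* It suffices to prove that, for integers $1\le R\le x^{1/10}$,
$$\sum_{R\le r<2R}\sum_a{}^{*}\,|S(a/r)|\ll R^{2/3}.\tag{3.1}$$
Choose $k$ with $q_k\le R^5<q_{k+1}$, and let $d(n):=f(n)-f(n-1)$. By (2.1) and (O1), we have $d(n+q_k)=d(n)$ unless $n\alpha$ is within $\|q_k\alpha\|$ of an endpoint of one of $A_1,\dots,A_{k+1}$. By (O3), there are $O(xR^{-5}\log 2R)$ such $n\le3x$. Hence
$$f(n+h+tq_k)=f(n+h)+f(n+tq_k)-f(n)\qquad(0\le h<R^2,\ 0\le t<R)$$
for all $n\sim x$ outside a set $\mathcal E$ of size $O(xR^{-2}\log2R)$.

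In $S(\beta)$, replace $n$ by $n+h+tq_k$ and average over $h,t$. The error is $O(R^6/x)$, contributing $O(1)$ to (3.1). By Cauchy's inequality and the large sieve, the terms $n\in\mathcal E$ contribute $\ll R\sqrt{|\mathcal E|/x}\ll\sqrt{\log 2R}$.

For any other $n$, the average has modulus $|U_1(\beta)U_2(\beta)|$, where
$$U_1(\beta):=\frac1{R^2}\sum_{0\le h<R^2}\mathrm e(f(n+h)-\beta h),\qquad U_2(\beta):=\frac1R\sum_{0\le t<R}\mathrm e(f(n+tq_k)-\beta tq_k).$$
Summing over the fractions in (3.1), the large sieve gives $\sum|U_1|^2\ll1$. Orthogonality modulo $r$ gives
$$\sum|U_2|^2\ll\sum_{r<2R}(r,q_k)\ll R\tau(q_k)\ll R^{4/3}.$$
Cauchy's inequality now yields (3.1). ∎

We have $\Lambda^\sharp=\sum_{r\mid P}\mu(r)c_r/\varphi(r)$ and $\sum_{n\le2x}|c_r(n)|\le2x\tau(r)$. Rankin's method therefore gives
$$\sum_{n\sim x}\Big|\Lambda^\sharp(n)-\sum_{r\mid P,\ r\le x^{1/10}}\frac{\mu(r)}{\varphi(r)}c_r(n)\Big|\ll xe^{-\sqrt\ell}.\tag{3.2}$$

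We next split $\mathrm e(f)$ into two parts. Put
$$\delta:=\ell^{-100},\qquad B:=\delta^{-5},\qquad L:=\delta^{-100},\qquad y:=\sqrt x/L^{20},$$
and let $q=q_k$ be defined by $q_k\le x/L<q_{k+1}$. Let $\Xi$ be the indicator function of the integers with no prime factor $\le y$.

Let $K_0\ll\ell$ be the least index with $q_{K_0}>2x$. Define $u(t):=\mathrm e(\vartheta_j-f(q_j-1))$ if $t+\alpha\in A_j\smallsetminus A_{j+1}$ with $j<K_0$, and $u(t):=1$ if $t+\alpha\in A_{K_0}$. This step function has variation $O(\ell)$. Define $g$ on $\mathbb Z$ by
$$g(0)=1,\qquad g(n+1)=u(n\alpha)g(n).$$
By (2.1), $g=\mathrm e(f)$ on $[0,2x]$.

Consider the unitary operator $U\Phi(t):=u(t)\Phi(t+\alpha)$ on $L^2(\mathbb T)$, and put $u_h:=U^h1$. Then $g(n+h)=u_h(n\alpha)g(n)$, and $u_h$ has variation $O(|h|\ell)$. Let $\nu$ be the probability measure on $\mathbb T$ with $\int u_h=\int\mathrm e(h\beta)\,d\nu(\beta)$.

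The sequence $g$ is locally quasi-periodic with period $q$. Indeed, $\chi(n):=g(n+q)/g(n)$ satisfies
$$|\chi(n+1)-\chi(n)|=|u((n+q)\alpha)-u(n\alpha)|.$$
By (O3), the short arcs joining $n\alpha$ to $(n+q)\alpha$ have disjoint interiors for $q_{k+1}$ consecutive $n$. Hence, over any interval of length $O(x)$,
$$\sum_n|\chi(n+1)-\chi(n)|\ll\ell L.\tag{3.3}$$
Let $\omega(n_0;X)$ be the variation of $\chi$ on $[n_0-X,n_0+X]$. If $n$ and $n+tq$ lie in this interval, then
$$|g(n+tq)-\chi(n_0)^tg(n)|\le|t|\,\omega(n_0;X).\tag{3.4}$$

If $q\le L^{30}$, put $g_1:=g$ and $g_2:=0$. Otherwise, put
$$Y:=\frac{\min(q,\sqrt x)}{L^2},\qquad J:=YL,\qquad H:=\Big\lfloor\frac{\min(q,x^{2/5})}{L^3}\Big\rfloor,\qquad H_0:=\lfloor\delta H\rfloor.$$
Divide $\mathbb T$ into $H_0$ equal arcs, and call an arc *heavy* if its $\nu$-measure exceeds $\delta$. The heavy arcs and their neighbours form a set of length $O(1/\delta^2H)$. Let
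$$w(\beta)=\sum_{|h|<H}w_h\mathrm e(h\beta)$$
be the convolution of its indicator function with the Fejér kernel of order $H$. Then $0\le w\le1$, $|w_h|\ll1/\delta^2H$, and $1-w\ll\delta$ on heavy arcs. Define
$$g_1(n):=\sum_hw_hg(n+h),\qquad g_2:=g-g_1.$$
Both functions are $O(\delta^{-2})$. By Plancherel's formula, $\sum_{1\le n\le4x}|g_i(n)|^2\ll x$.

With $F:=1-\sum_hw_hu_h$ and $\Psi_h:=(U^hF)\overline F$, we have
$$g_2(n+h)\overline{g_2(n)}=\Psi_h(n\alpha).$$
For $|h|\le Y$, the function $\Psi_h$ has modulus at most $B$ and variation at most $BY$. Its integral is
$$\gamma(h):=\int_{\mathbb T}\Psi_h=\int_{\mathbb T}\mathrm e(h\beta)\{1-w(\beta)\}^2\,d\nu(\beta).$$
The measure $(1-w)^2\nu$ has total mass at most 1, and gives mass $O(\delta)$ to every arc of length $1/Y$. Integrating a Fejér kernel in $\beta-\beta'$ against two copies of it, we get $\sum_{|h|\le Y}|\gamma(h)|^2\ll\delta Y$. Thus
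$$|\gamma(0)|\le1,\qquad\sum_{|h|\le Y}|\gamma(h)|\ll Y\sqrt\delta.\tag{3.5}$$

**Lemma 3.2.** *We have*
$$\sum_{n\sim x}\{\Lambda(n)-\Lambda^\sharp(n)\}g_1(n)\ll\frac x\ell,\qquad\sum_{n\sim x}\Xi(n)|g_1(n)|^2\ll\frac{x\log\ell}\ell.$$

*Proof.* Let $Z:=\lceil x^{2/5}\rceil$. For each integer $n_0\in[x,2x+1]$, define a sequence $\tilde g$ as follows.

* If $q\le x^{2/5}$, put $q':=q$. Let $\tilde g=g$ on $[n_0,n_0+q)$ and $\tilde g(n+q)=\chi(n_0)\tilde g(n)$.
* If $q>x^{2/5}$, put $q':=4Z$. Let $\tilde g$ be the $q'$-periodic extension of $g$ from $[n_0-2Z,n_0+2Z)$.

In both cases, for some real $\xi$,
$$\tilde g(n)=\sum_{j\bmod q'}b_j\,\mathrm e((\xi+j/q')n),\qquad\sum_j|b_j|^2=1.$$
If $q\le L^{30}$, put $T:=\tilde g$. Otherwise put $T(n):=\sum_hw_h\tilde g(n+h)$. This has coefficients $b_jw(\xi+j/q')$, and
$$\sum_jw(\xi+j/q')^2=q'\sum_h|w_h|^2\ll L^3/\delta^2.$$
In either case, $T$ is a combination of linear phases whose coefficients have moduli summing to at most $L^{15}$.

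Let $\varrho(n_0):=\max_{|n-n_0|\le Z}|g_1(n)-T(n)|$. It vanishes if $q>x^{2/5}$. Otherwise (3.4) gives $\varrho(n_0)\ll BZ\omega(n_0;2Z)$. Since also $\varrho\ll L^{15}$, it follows from (3.3) that
$$\sum_{n_0}\{\varrho(n_0)+\varrho(n_0)^2\}\ll x^{9/10}.$$
Average over the intervals $I=(t,t+Z]$, $x\le t\le2x$, with $n_0=\lceil t\rceil$. The first assertion follows from Theorem 2.2.

For the second, let $|\lambda_d|\le1$ be upper bound sieve weights of level $x^{1/10}$ for the primes in $[L^{40},x^{1/20}]$. Then $\Xi\le\lambda*1$ and $\kappa:=\sum\lambda_d/d\ll(\log\ell)/\ell$. Moreover,
$$\lambda*1=\kappa+\sum_{L^{40}\le r\le x^{1/10}}\kappa_rc_r,\qquad\kappa_r:=\sum_{r\mid d}\frac{\lambda_d}d\ll\frac\ell{L^{40}}.$$
The fractions $a/r$ involved are $x^{-1/5}$-spaced, so $\sum_{a/r}\min(Z,\|\beta+a/r\|^{-1})\ll Z$ for every $\beta$. Expanding $|T|^2$, we obtain
$$\sum_{n\in I}\Xi(n)|T(n)|^2\le\kappa\sum_{n\in I}|T(n)|^2+O(Z\ell/L^{10}).$$
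We conclude by averaging over $I$ and using the mean square bounds for $g_1$ and $\varrho$. ∎

The next two lemmas are trivial when $g_2=0$, so we assume $q>L^{30}$ in their proofs.

**Lemma 3.3.** *We have* $\sum_{n\sim x}\Lambda^\sharp(n)g_2(n)\ll x/\ell^2$.

*Proof.* Put $\hat g_2(\beta):=\sum_{n\sim x}g_2(n)\mathrm e(-\beta n)$ and apply (3.2). Since
$$\hat g_2(\beta)=\{1-w(\beta)\}xS(\beta)+O(BH),$$
Lemma 3.1 shows that the moduli $r>\ell^8$ contribute $O(x/\ell^2)$.

The Denjoy–Koksma inequality, applied to blocks of $q$ integers, gives
$$\sum_{n\sim x}\Psi_h(n\alpha)=x\gamma(h)+O(xBY/q+Bq)=x\{\gamma(h)+O(\delta)\}\qquad(|h|\le Y).$$
By van der Corput's inequality and (3.5), we get $\hat g_2(\beta)\ll x\delta^{1/4}$ for all $\beta$. This is sufficient for $r\le\ell^8$. ∎

**Lemma 3.4.** *For $z/2\le M\le y$, $N:=x/M$ and $|b_n|\le1$, we have*
$$\Sigma:=\sum_{M<p\le2M}\Big|\sum_{N<n\le2N}b_ng_2(pn)\Big|\ll\frac x{\ell^9}.$$

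*Proof.* The primes dividing $q$ contribute $O(\ell BN)$ and are discarded. Let $\Sigma(\mathcal M)$ be the subsum over a set $\mathcal M$ of the remaining primes. For positive integers $v,R$ with $vR\le N$, the inequalities of Cauchy and van der Corput give
$$\Sigma(\mathcal M)^2\ll\frac{|\mathcal M|N}R\sum_{|r|<R}\ \sum_{N<n\le2N}\Big|\sum_{p\in\mathcal M}g_2(pn+prv)\overline{g_2(pn)}\Big|.\tag{3.6}$$

*First case: $M\le Y/\ell^{20}$.* Let $\mathcal M$ consist of all the remaining primes, and take $v=1$, $R=\lfloor Y/2M\rfloor$. The innermost summand is then $\Psi_{pr}(pn\alpha)$, with $|pr|\le Y$.

An arc of length $O(1/N)$ contains $O((MJ/q+1)(q/N+1))$ of the points $i\alpha$ with $|i|\le2MJ$. Each such $i\ne0$ has $O(\ell)$ prime factors. So Lemma 2.1 applies with
$$\Delta\ll\ell M\Big(\frac JN+\frac Jq+\frac qx+\frac1M\Big)\ll\frac{\ell M}L.$$
Using (3.5), we obtain
$$\Sigma^2\ll\frac xR\sum_{|r|<R}\Big\{N\sum_p|\gamma(pr)|+\delta x\Big\}\ll x^2\Big(\frac1R+\ell\sqrt\delta\Big)\ll\frac{x^2}{\ell^{20}}.$$

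*Second case: $M>Y/\ell^{20}$.* Since $M\le y$, we have $q<\sqrt x$, $Y=q/L^2$ and $J=q/L$. We shorten the shifts by reducing them modulo $q$.

Put $R:=\lceil\ell^{20}\rceil$ and $V:=2RL^2$. Split $(M,2M]$ into $O(M/G)$ intervals of length at most $G:=q^{3/4}$, and let $\mathcal M$ be the set of remaining primes in one of them. Apply Dirichlet's theorem to one element of $\mathcal M$. Since $V^2\le q^{1/4}$, we find integers $1\le v\le V$ and $0\le t\ll VM/q$ such that
$$p^*:=vp-tq\quad\text{satisfies}\quad|p^*|\le q/V+VG\le Y/R\qquad(p\in\mathcal M).$$

Cover $(N,2N]$ by blocks of $q$ consecutive integers. For $n$ in the block starting at $n_1$, (3.4) and the definition of $g_2$ give
$$g_2(pn+prv)\overline{g_2(pn)}=\chi(pn_1)^{rt}\,\Psi_{rp^*}(pn\alpha)+O\big(BRt\,\omega(pn_1;4Mq)\big).$$
For fixed $p$, the points $pn_1$ are at least $Mq$ apart. By (3.3), the error terms therefore sum over $n$ to
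$$\ll qBRt\,\ell L\ll L^4M\ll\delta N.$$

We apply Lemma 2.1 on each block. Write $a/q$ for the convergent of $\alpha$. For $|j|\le J$ we have $|jp(\alpha-a/q)|\le2M/x\le1/q$. So if $jp\alpha$ lies in a given arc of length $1/q$, then $jp$ lies in one of $O(1)$ classes modulo $q$.

Fix such a class $c$, attained with $0<|j|\le J$. Then $d:=(c,q)=(j,q)\le J$, and $q':=q/d\ge L$. The prime $p$ determines $j$. Moreover, $(c/d)\overline p$ lies modulo $q'$ in $[-q'/L,q'/L]$, where $\overline p$ is the inverse of $p$ modulo $q'$.

By completion and Weil's bound for Kloosterman sums, an interval of length $X\le q'$ contains $O(X/L+q'^{2/3})$ integers prime to $q'$ with the latter property. Consequently
$$\Delta\ll G/L+(G/q'+1)q'^{2/3}\ll G/L^{1/3}.$$
The sum over $n$ in (3.6) is thus $\ll N\sum_{p\in\mathcal M}|\gamma(rp^*)|+\delta NG$. Summing over the sets $\mathcal M$ by Cauchy's inequality, we find
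$$\Sigma^2\ll\frac xR\sum_{|r|<R}\Big\{N\sum_p|\gamma(rp^*)|+\delta x\Big\}.$$

If $p^*=h$, then $p$ divides a positive integer $h+tq\le x$ with $0\le t\ll VM/q$. Hence each $h$ arises from $O(\ell RM/Y)$ primes. By (3.5),
$$\Sigma^2\ll x^2\big(1/R+\ell R\sqrt\delta\big)\ll x^2/\ell^{20}.\qquad∎$$

We can now finish the proof. Let $P^-(n)$ be the least prime factor of $n$. Buchstab's identity reads
$$\sum_{n\sim x}\Xi(n)g_2(n)=\frac{\varphi(P)}P\sum_{n\sim x}\Lambda^\sharp(n)g_2(n)-\sum_{z\le p\le y}\ \sum_{\substack{pn\sim x\\P^-(n)\ge p}}g_2(pn).$$
Split the range of $p$ into $O(\ell^7)$ intervals $(M,M']$ with $M'\le M(1+\ell^{-6})$. In each, replace the conditions on $n$ by $Mn\sim x$ and $P^-(n)>M$.

This affects $O(x/p\ell^6)$ values of $n$ for each $p$, hence $O(x/\ell^5)$ pairs $(p,n)$ in all. Each integer is the product of $O(\ell)$ such pairs. By Cauchy's inequality and the mean square bound for $g_2$, the error is $O(x/\ell^2)$. Lemmas 3.3 and 3.4 then give
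$$\sum_{n\sim x}\Xi(n)g_2(n)\ll x/\ell^2.\tag{3.7}$$

A composite $n\sim x$ with $\Xi(n)=1$ is a product of two primes. The number of these is
$$\ll\sum_{y<p\le\sqrt{2x}}\frac x{p\ell}\ll\frac{x\log\ell}{\ell^2}.\tag{3.8}$$
Proper prime powers are negligible. Apart from them, $\Xi-\Lambda/\ell$ vanishes on $n\sim x$ outside the support of $\Xi$, and its squares sum to $O(x\log\ell/\ell^2)$. By Cauchy's inequality and the second estimate of Lemma 3.2,
$$\sum_{n\sim x}\{\Xi(n)-\Lambda(n)/\ell\}g_1(n)\ll\frac{x\log\ell}{\ell^{3/2}}.$$

The first estimate of Lemma 3.2 lets us replace $\Lambda g_1$ by $\Lambda^\sharp g_1$, and Lemma 3.3 lets us replace this by $\Lambda^\sharp g$. Combining with (3.7), (3.2) and Lemma 3.1, we obtain, for $1\le Q<z$,
$$\frac\ell x\sum_{n\sim x}\Xi(n)\mathrm e(f(n))=\sum_{r\le Q}\frac{\mu(r)}{\varphi(r)}\sum_a{}^{*}\,S(a/r)+O\Big(\frac1{Q^{1/4}}+\frac{\log\ell}{\sqrt\ell}\Big).\tag{3.9}$$
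By (3.8), the left-hand sum may be restricted to primes. By Lemma 3.1, the main term is $O(1)$. Theorem 1.1 follows on applying (3.9) with $x/2^j\ge\sqrt x$ $(j\ge1)$ in place of $x$, summing, and estimating the remaining range trivially. ∎

## 4. Proof of Theorem 1.2

For real $\vartheta,\beta$, put $\eta_k:=\vartheta-\beta q_k\in\mathbb T$ and
$$\sigma_k:=\frac1{q_k}\sum_{0\le n<q_k}\mathrm e(\vartheta s(n)-\beta n),\qquad\sigma_k^*:=\max(|\sigma_k|,|\sigma_{k-1}|).$$
By (O2), for any interval $I\subset\mathbb N$,
$$\Big|\sum_{n\in I}\mathrm e(\vartheta s(n)-\beta n)\Big|\le|I|\sigma_k^*+2q_k.\tag{4.1}$$
Sorting by the leading digit gives the classical recurrence (cf. [2])
$$\sigma_{k+1}=(1-\lambda_k)\frac{\sigma_k}{a_{k+1}}\sum_{0\le j<a_{k+1}}\mathrm e(j\eta_k)+\lambda_k\mathrm e(a_{k+1}\eta_k)\sigma_{k-1}\qquad(k\ge1),\tag{4.2}$$
where now $\lambda_k:=q_{k-1}/q_{k+1}\le1/2$. In particular, $\sigma_k^*$ is non-increasing.

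Put $d_k:=\min(1,a_{k+1}\|\eta_k\|)^2$ if $a_{k+1}\ge2$, and $d_k:=0$ otherwise. From now on, $c_0$ denotes a positive absolute constant which may vary.

**Lemma 4.1.** (i) *We have $\sigma_K^*\ll\exp\big(-c_0\sum_{1\le k\le K}d_k\big)$.*

(ii) *If $\eta_k$ takes finitely many values and $\sum_{\eta_k\ne0}(1-q_k/q_{k+1})=\infty$, then $\sigma_k^*\to0$.*

*Proof.* By (4.2), $|\sigma_{k+1}|\le(1-c_0d_k)\sigma_k^*$. A second application gives $\sigma_{k+2}^*\le(1-c_0d_k/2)\sigma_k^*$. Iterating separately over even and odd $k$ proves (i).

For (ii), suppose that $\sigma_k^*\to\rho>0$. By (i), for large $k$ the relation $\eta_k\ne0$ forces $a_{k+1}=1$. For large $k$ we therefore have
$$\sigma_{k+1}=(1-\lambda_k)\sigma_k+\lambda_k\mathrm e(\eta_k)\sigma_{k-1},$$
whence
$$|\sigma_{k+1}|^2=(1-\lambda_k)|\sigma_k|^2+\lambda_k|\sigma_{k-1}|^2-v_k,\qquad v_k:=\lambda_k(1-\lambda_k)|\sigma_k-\mathrm e(\eta_k)\sigma_{k-1}|^2.$$
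It follows that $(\sigma^*_{k+2})^2\le(\sigma_k^*)^2-v_k/2$, so $\sum v_k<\infty$.

Since $|\sigma_{k+1}-\sigma_k|^2\le v_k$, we get $\sigma_k-\sigma_{k-1}\to0$ and $|\sigma_k|\to\rho$. For large $k$ with $\eta_k\ne0$, this gives $v_k\gg\lambda_k=1-q_k/q_{k+1}$, a contradiction. ∎

Let $\vartheta$ be irrational, or of the form $j/m\notin\mathbb Z$ with $m$ satisfying (1.2). Let $\beta$ be rational, so that $\eta_k$ takes finitely many values. We check the divergence required in Lemma 4.1(ii).

If $\vartheta$ is irrational, then $\eta_k$ never vanishes, and the series diverges because $q_{k+2}\ge2q_k$.

If $\vartheta=j/m$, let $\varpi$ be a prime factor of its reduced denominator. Whenever $\eta_k=\eta_{k'}=0$, we have
$$\vartheta q_k\equiv\beta q_kq_{k'}\equiv\vartheta q_{k'}\pmod1.$$
So all $q_k$ with $\eta_k=0$ lie in one class modulo $\varpi$, and (1.2) gives the divergence.

By (4.1), $\mathrm e(\vartheta s(n)-\beta n)$ thus has mean value zero for every rational $\beta$. Apply Theorem 1.1 to $f=\vartheta s$, and let first $x$ and then $Q$ tend to infinity. We get
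$$\sum_{p\le x}\mathrm e(\vartheta s(p))=o(\pi(x)).$$
Weyl's criterion and orthogonality modulo $m$ complete the proof. ∎

## 5. Proof of Theorem 1.3

Fix $\epsilon:=1/200$. Call $k\ge2$ *good* if $a_k,a_{k+1},a_{k+2}\ge2$, and put
$$D_K(\vartheta):=\sum_{k\le K,\ k\text{ good}}\|a_{k+1}\vartheta\|^2.$$
In $\mathbb T$ we have $a_{k+1}\vartheta=a_{k+1}\eta_k+\eta_{k-1}-\eta_{k+1}$. For good $k$, this gives $\|a_{k+1}\vartheta\|^2\ll d_{k-1}+d_k+d_{k+1}$. By Lemma 4.1(i), uniformly in $\beta$,
$$\sigma_K^*\ll\exp\{-c_0D_K(\vartheta)\}.\tag{5.1}$$

**Lemma 5.1.** *For almost every $\alpha$, all large $K$ and all real $\vartheta$, we have*
$$\log q_K\asymp K,\qquad\sum_{k\le K}a_k\ll K^{1+\epsilon},\qquad D_K(\vartheta)\ge c_0K\|\vartheta\|-O(\log K).$$

*Proof.* The first two estimates are classical; see [8]. So is the fact that, for Lebesgue measure, the probability of $a_k=a$ given $a_1,\dots,a_{k-1}$ is $\gg1/a^2$.

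Now $\sum_{a\ge2}\|a\vartheta\|^2/a^2\gg\|\vartheta\|$. For $\|\vartheta\|\le1/4$ this follows from the terms $a\le1/(2\|\vartheta\|)$, and otherwise from $a=2,3$. Conditioning successively on disjoint triples of partial quotients, we obtain
$$\int_0^1e^{-D_K(\vartheta)}\,d\alpha\ll e^{-c_0K\|\vartheta\|}.$$
Hence, outside a set of $\alpha$ of measure $O(K^{-2})$, we have $D_K(\vartheta)\ge c_0K\|\vartheta\|-4\log K$ for all $\vartheta\in K^{-2}\mathbb Z$. The Borel–Cantelli lemma applies. By the second estimate, $D_K$ has Lipschitz constant $O(K^2)$, so the bound extends to all $\vartheta$. ∎

Fix such an $\alpha$; implied constants may now depend on it. We use the notation of Section 3 with $f=\vartheta s$. By Lemma 5.1, $q=x^{1-o(1)}$, so $H_0\ge x^{1/3}$. Let $K\asymp\ell$ be the largest index with $q_K\le x^{1/5}$, and put
$$E(\vartheta):=\frac1x\sum_{n\sim x}\{\ell\,\Xi(n)-1\}\mathrm e(\vartheta s(n)).$$

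Suppose first that $\|\vartheta\|\ge\ell^{-1+\epsilon}$. By (4.1), (5.1) and Lemma 5.1, the average of $\mathrm e(\vartheta s(n)-\beta n)$ over any interval of length at least $x^{1/3}$ is $O(\delta)$, uniformly in $\beta$. The $\nu$-measure of the arc of length $1/H_0$ centred at $\beta$ is
$$\ll\int_{\mathbb T}\Big|\frac1{H_0}\sum_{0\le h<H_0}u_h(t)\mathrm e(-\beta h)\Big|^2dt\ll\delta^2+\frac{H_0}x.$$
For the last bound, evaluate the integral as a mean value over the points $t=n\alpha$. Outside a set of $n$ of density $O(H_0/x)$, we have $u_h(n\alpha)=\mathrm e(f(n+h)-f(n))$ for all $0\le h<H_0$.

So no arc is heavy, and $g_2=g$. Since also $S(0)\ll\delta$, estimate (3.7) gives $E(\vartheta)\ll1/\ell$.

Suppose next that $\|\vartheta\|<\ell^{-1+\epsilon}$, and apply (3.9) with $Q=\ell^{1/3}$. Let $\beta=a/r$ be reduced, with $2\le r\le Q$. Since $r$ cannot divide both $q_{k-1}$ and $q_k$, every good $k$ satisfies $d_{k-1}+d_k\gg Q^{-2}$. There are at least $D_K(1/2)\gg\ell$ good indices $k\le K$. Lemma 4.1(i) and (4.1) give $S(a/r)\ll\delta$. Therefore $E(\vartheta)\ll\ell^{-1/12}$.

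For $n\sim x$, the function $s(n)$ takes $O(\ell^{1+\epsilon})$ values. By Cauchy's inequality and Parseval's formula,
$$\sum_{k\ge0}\Big|\frac1x\sum_{\substack{n\sim x\\s(n)=k}}\{\ell\,\Xi(n)-1\}\Big|\ll\Big(\ell^{1+\epsilon}\int_0^1|E(\vartheta)|^2d\vartheta\Big)^{1/2}\ll\ell^{-1/12+\epsilon}\ll\ell^{-1/13}.$$
Removing the composite integers from $\Xi$ by (3.8) and summing over dyadic ranges, we obtain (1.3).

It remains to count the omitted values. Let $X$ be a large integer, and let $\mathcal K$ be the set of $k\in(X,2X]$ not of the form $s(p)$. Put $N:=40X$, so that $q_N\ge2^{20X}$. At most $\binom{42X}{2X}\le q_N/2$ integers $n<q_N$ satisfy $s(n)<2X$.

Fix $k\in\mathcal K$. For any other $n<q_N$, let $j$ be the least index with $\varepsilon_0(n)+\dots+\varepsilon_j(n)\ge k$. Deleting the higher digits and lowering $\varepsilon_j$ if necessary, we get an integer $n'<q_{j+1}$ with $s(n')=k$.

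The pair $(j,n')$ determines the lowest $j$ digits of $n$. By (O1)–(O3), it therefore arises from $O(q_N/q_j)$ integers $n$. Hence
$$1\ll\sum_{0\le j<N}\frac{a_{j+1}}{q_{j+1}}\,\#\{n<q_{j+1}:s(n)=k\}.$$
Summing over $k\in\mathcal K$ and applying (1.3) and Lemma 5.1, we find
$$|\mathcal K|\ll\sum_{1\le j\le N}\frac{a_j}{j^{1/13}}\ll X^{12/13+\epsilon}\ll X^{13/14}.$$
A dyadic summation completes the proof. ∎

## References

[1] V. Berthé, Autour du système de numération d'Ostrowski, *Bull. Belg. Math. Soc. Simon Stevin* **8** (2001), 209–239.

[2] J. Coquet, G. Rhin & Ph. Toffin, Représentations des entiers naturels et indépendance statistique 2, *Ann. Inst. Fourier* **31** (1981), 1–15.

[3] M. Drmota, C. Müllner & L. Spiegelhofer, *Primes as sums of Fibonacci numbers*, Mem. Amer. Math. Soc.; arXiv:2109.04068.

[4] W. Duke, J. Friedlander & H. Iwaniec, Equidistribution of roots of a quadratic congruence to prime moduli, *Ann. of Math.* **141** (1995), 423–441.

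[5] A. O. Gelfond, Sur les nombres qui ont des propriétés additives et multiplicatives données, *Acta Arith.* **13** (1968), 259–265.

[6] H. Iwaniec & E. Kowalski, *Analytic number theory*, Amer. Math. Soc., 2004.

[7] A. Kanigowski, M. Lemańczyk & M. Radziwiłł, Prime number theorem for analytic skew products, *Ann. of Math.* **199** (2024), 591–705.

[8] A. Ya. Khinchin, *Continued fractions*, University of Chicago Press, 1964.

[9] K. Matomäki, M. Radziwiłł, X. Shao, T. Tao & J. Teräväinen, Higher uniformity of arithmetic functions in short intervals II. Almost all intervals, arXiv:2411.05770.

[10] C. Mauduit & J. Rivat, Sur un problème de Gelfond : la somme des chiffres des nombres premiers, *Ann. of Math.* **171** (2010), 1591–1646.

[11] O. Ramaré & I. Z. Ruzsa, Additive properties of dense subsets of sifted sequences, *J. Théor. Nombres Bordeaux* **13** (2001), 559–581.

[12] A. M. Rockett & P. Szüsz, *Continued fractions*, World Scientific, 1992.
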